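\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\newcounter{para}[subsection]
\renewcommand{\thepara}{\thesubsection.\arabic{para}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara.}\ }

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theoU}{Theorem}
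\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title[Multiplication and secret sharing over the integers]{On bilinear complexity and multiplicative secret sharing over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product in the ring of integers of a number field of degree $n$, and the product of two polynomials of degree less than $n$, are given by bilinear formulas with \emph{integer coefficients} and $O(n)$ multiplications, the constant being absolute. This extends to $\ZZ$ the theorem of D.~V.~and G.~V.~Chudnovsky on finite fields. We also construct black-box secret sharing schemes with shares of bounded size which are strongly multiplicative against any fixed fraction less than $1/3$ of the players.

Both results are obtained by interpolation on two towers of curves over number fields. In each tower a point splits completely, and bad reduction is confined to a single rational prime.
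\end{abstract}

\maketitle

\noindent{\footnotesize\emph{Mathematics Subject Classification (2020).} 68Q17, 14H30, 11R32, 11G30, 94A62.}

\noindent{\footnotesize\emph{Keywords.} Bilinear complexity, polynomial multiplication, black-box secret sharing, pro-$\ell$ fundamental group, Golod--Shafarevich inequality.}

\section{Introduction}

Let $\Lambda$ be a commutative algebra which is free of rank $n$ over a ring $R$. Its \emph{bilinear complexity} $\mu_R(\Lambda)$ is the least $r$ for which there are linear forms $u_i,v_i\colon\Lambda\to R$ and elements $w_i\in\Lambda$ such that
\begin{equation}\label{eq:formula}
ab=\sum_{i=1}^r u_i(a)\,v_i(b)\,w_i\qquad\text{for all } a,b\in\Lambda .
\end{equation}
One always has $\mu_R(\Lambda)\geq n$. If $R$ is an infinite field and $\Lambda$ is generated by one element, Lagrange interpolation gives $\mu_R(\Lambda)\leq 2n-1$. A finite field has too few points for this, but the Chudnovskys discovered that a linear bound is restored by interpolating on curves with many points; see \cite{CC88,STV92} and the survey \cite{Survey}.

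The case $R=\ZZ$ is the universal one, since an integral formula for the product of two polynomials is valid over every ring of coefficients. Such formulas exist with $O(n\log n)$ terms \cite{Kam88,CK91}. Recursive interpolation in the manner of \cite{LSW83} slows the growth further, but loses a constant factor at each level of the recursion. To our knowledge it has remained open whether $O(n)$ terms suffice. Gluing formulas found for the separate primes yields only a congruence in place of Eq.~\eqref{eq:formula}.

The same difficulty arises in secret sharing. A \emph{black-box} scheme, introduced in \cite{DF94}, is given by integer matrices and so works over every finite abelian group. For $n$ players and a nontrivial exact threshold, shares must have size of order $\log n$, and this is attained \cite{CF02}. It is also attained by schemes which allow shared secrets to be multiplied, as secure computation requires \cite{CFIK03}. With a gap proportional to $n$ between privacy and reconstruction, two kinds of schemes with shares of bounded size are known. Multiplicative ones exist over a fixed finite field \cite{CC06,CCCX09} and over $\ZZ/p^m\ZZ$ \cite{CRX21}. Black-box ones were obtained by Cramer and Xing \cite{CX20}, by a gluing of codes which does not provide multiplication. This leaves the question whether one scheme can have both properties.

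\bigskip

We answer the two questions affirmatively. For the first, see Theorem~\ref{theo:rank} and Corollary~\ref{cor:poly}:

\begin{theoU}[A]
There is an absolute constant $C$ such that
\[
\mu_\ZZ(\Lambda)\leq Cn
\]
whenever $\Lambda$ is the ring of integers of a number field of degree $n$, or $\Lambda=\ZZ[X]/(f)$ with $f$ monic of degree $n$. In particular, two polynomials of degree less than $n$ can be multiplied by an integral bilinear formula with at most $2Cn$ terms.
\end{theoU}

For the second, see Definition~\ref{defi:scheme} and Theorem~\ref{theo:sharing}:

\begin{theoU}[B]
There is an absolute constant $C'$ with the following property. For $0<\varepsilon\leq1$ and $0\leq t\leq n$, there is a black-box scheme which distributes a vector of $n$ secrets among $n$ players, with shares of size at most $C'/\varepsilon$, such that any $t$ players learn nothing. For every $k\geq1$, any $k(t+\varepsilon n)$ players recover the product of $k$ secret vectors, linearly, from the products of their own shares.
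\end{theoU}

The proofs interpolate on curves over a \emph{fixed} number field whose number of rational points is proportional to the genus. Such curves come from infinite towers in which a point splits completely. The existence of these towers was a question of Ihara and of Frey--Kani--V\"olklein \cite{FKV99}. It was recently settled with the Golod--Shafarevich inequality by Keller and Pagano \cite{KP26}; see also Chenal \cite{Che26}. We follow them in using this inequality. Our purpose requires two towers \emph{with no bad prime in common}, but allows any finite extension of the ground field, and \S\ref{sec:towers} gives a short construction suited to these terms. It rests on the cyclotomic action of the Galois group on inertia generators, and on a count showing that the Galois image has fewer generators than the geometric fundamental group.

Evaluation with multiplicities, as in \cite{CO10}, then bounds the complexity of the divisors on these curves (Proposition~\ref{prop:divisor}). A given ring of integers need not be the ring of such a divisor. In \S\ref{sub:comparison} we show that it is $p$-adically close to a linear image of one, and that the error costs only $2n-1$ further multiplications. Finally, \S\ref{sec:integers} removes denominators by combining formulas with coprime denominators, a device taken from \cite{CK91} and \cite{CF02}.

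\bigskip

Both bounds are optimal up to the value of the constants. These constants are very large, and we make no claim on the size of the coefficients or on the number of additions; see \S\ref{para:outlook}.

\section{Split Towers with One Bad Prime}\label{sec:towers}

Let $\ell$ be a prime. We first give a condition under which a group of automorphisms of a free pro-$\ell$ group has an open subgroup with infinite coinvariants. We then verify it for the Galois action on the fundamental group of the affine line with the $\ell$-th roots of unity removed.

\subsection{Coinvariants of Free Pro-$\ell$ Groups}

Let $F$ be the free pro-$\ell$ group on $\gamma_1,\dots,\gamma_d$, with Frattini subgroup $\Phi(F)$. Its completed group algebra $\Omega=\FF_\ell[[F]]$ is the ring of noncommutative power series in the $X_i=\gamma_i-1$. We write $I$ for the augmentation ideal, so that $I/I^2\simeq F/\Phi(F)$. We use the Golod--Shafarevich theorem in its inhomogeneous form.

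\begin{theo}[\cite{GS64,Vin65}, see \cite{Ers12} \S2]\label{theo:GS}
Let $(r_j)$ be a family of elements of $\Omega$ with $r_j\in I^{m_j}$ and $m_j\geq2$, each value of $m_j$ occurring finitely often. If
\[
1-d\tau+\sum_j\tau^{m_j}<0\qquad\text{for some }0<\tau<1,
\]
then the quotient of $\Omega$ by the closed two-sided ideal generated by the $r_j$ has infinite dimension.
\end{theo}

The next proof makes relations cheap by making them deep, as in the cutting of class field towers \cite{HMR21}.

\begin{prop}\label{prop:coinv}
Let $G\subset\Aut(F)$ be a closed subgroup which acts trivially on $F/\Phi(F)$ and is topologically generated by $s$ elements, with $1\leq s<d$. Then $F$ has an infinite $G$-equivariant quotient $\Gamma$ on which an open subgroup of $G$ acts trivially.
\end{prop}

\begin{proof}
The group $G$ acts continuously on the algebra $\Omega$. It acts trivially on $I/I^2$, hence on every $I^m/I^{m+1}$. If $\sigma_1,\dots,\sigma_s$ generate $G$, the linear operators $Y_j=\sigma_j-1$ therefore map $I^m$ into $I^{m+1}$. For each of the $s^m$ words $w$ of length $m$ in the $Y_j$, we get $w(X_i)\in I^{m+1}$.

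Choose $\tau$ with $1/d<\tau<1/s$, and then $M\geq1$ so large that
\[
1-d\tau+d\sum_{m\geq M}s^m\tau^{m+1}<0 .
\]
Let $J$ be the closed two-sided ideal generated by all $w(X_i)$ with $w$ of length at least $M$. By Theorem~\ref{theo:GS}, the algebra $\Omega/J$ has infinite dimension. The image $\Gamma$ of $F$ in $(\Omega/J)^\times$ spans a dense subspace, so it is infinite.

The closed linear span of the generators of $J$ is stable under the $Y_j$, hence under $G$. Thus $G$ acts on $\Omega/J$ and on $\Gamma$. In $\Omega/J$, the elements $w(X_i)$ with $w$ of length less than $M$ span a \emph{finite} $G$-stable subspace which contains the $X_i$. The kernel of the action on this subspace is open in $G$. It fixes the topological generators $X_i$ of $\Omega/J$, so it acts trivially on $\Gamma$.
\end{proof}

\subsection{Galois Action and Roots of Unity}

From now on $\ell\in\{3,5\}$. Let $\zeta$ be a primitive $\ell$-th root of unity, and put
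\[
A_0=\ZZ[\zeta,1/\ell],\qquad U=\Spec A_0[x,1/(x^\ell-1)].
\]
The scheme $U$ is the complement of $\ell+1$ disjoint sections of $\PP^1_{A_0}$, and it has the section $x=0$.

\para Let $F$ be the maximal pro-$\ell$ quotient of $\pi_1(U_{\bar\QQ},0)$. It is free of rank $\ell$, on generators $\gamma_1,\dots,\gamma_\ell$ of inertia groups at the $\ell$-th roots of unity. Since $\ell$ is invertible in $A_0$, the homotopy exact sequence of \cite{SGA1}, XIII 4.3--4.4, applies to $U$ with its zero section. It says that the Galois action on $F$ factors through $\pi_1(\Spec A_0)$, and it gives a surjection
\begin{equation}\label{eq:homotopy}
\pi_1(U,0)\longrightarrow F\rtimes\pi_1(\Spec A_0)
\end{equation}
under which the geometric generic fibre maps onto the first factor and the zero section onto the second.

\begin{lem}\label{lem:generators}
The image $G$ of $\pi_1(\Spec A_0)$ in $\Aut(F)$ acts trivially on $F/\Phi(F)$ and is topologically generated by $(\ell+1)/2$ elements.
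\end{lem}

\begin{proof}
The removed points are rational over $\QQ(\zeta)$. An element $\sigma$ of the absolute Galois group of this field therefore sends $\gamma_i$ to a conjugate of $\gamma_i^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character. Since $\chi(\sigma)\equiv1 \bmod \ell$, the action on $F/\Phi(F)$ is trivial.

The kernel of $\Aut(F)\to\Aut(F/\Phi(F))$ is a pro-$\ell$ group, hence so is $G$. Its number of generators is thus at most $\dim H^1(\Spec A_0,\FF_\ell)$. The ring $A_0$ is principal and contains $\zeta$, so Kummer theory identifies this group with $A_0^\times/A_0^{\times\ell}$. By the unit theorem $A_0^\times\simeq\ZZ/2\ell\ZZ\times\ZZ^{(\ell-1)/2}$, which gives dimension $(\ell+1)/2$.
\end{proof}

\para As $(\ell+1)/2<\ell$, Proposition~\ref{prop:coinv} applies and provides the curves that we need.

\begin{theo}\label{theo:tower}
For $\ell\in\{3,5\}$ there is a number field $K=K_\ell$ with the following property, where $A=\cO_K[1/\ell]$. For every $m\geq1$ there is a smooth projective curve $\cX$ over $A$, with geometrically connected fibres of genus $g\leq10m$, which has pairwise disjoint sections $P_0,\dots,P_m$. Moreover there is a function $x$, regular and \'etale near the $P_i$, which vanishes on them.
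\end{theo}

\begin{proof}
Let $\Gamma$ be the quotient of $F$ given by Proposition~\ref{prop:coinv} and Lemma~\ref{lem:generators}. An open subgroup of $\pi_1(\Spec A_0)$ acts trivially on $\Gamma$. It corresponds to a connected finite \'etale extension $A=\cO_K[1/\ell]$ of $A_0$. The map
\[
F\rtimes\pi_1(\Spec A)\longrightarrow\Gamma
\]
which is the projection on the first factor and is trivial on the second is then a homomorphism.

Let $q$ be the least power of $\ell$ exceeding $m$, so that $q\leq5m$. The infinite pro-$\ell$ group $\Gamma$ has a quotient of order $q$. By Eq.~\eqref{eq:homotopy} this quotient defines an \'etale Galois cover of $U_A$ of degree $q$. Its generic fibre is geometrically connected, and the preimage of the zero section consists of $q$ disjoint sections.

Let $\cX$ be the normalisation of $\PP^1_A$ in this cover. As $q$ is invertible in $A$, Abhyankar's lemma (\cite{SGA1}, XIII 5.5) shows that, \'etale locally along a removed section, $\cX$ is obtained by extracting a root of a coordinate. Hence $\cX$ is smooth and projective over $A$. By Stein factorisation all its geometric fibres are connected. There are at most $\ell+1$ branch points, so the Riemann--Hurwitz formula gives
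\[
2g-2\leq-2q+(\ell+1)(q-1),
\]
that is $g\leq(\ell-1)(q-1)/2\leq10m$.
\end{proof}

\section{Interpolation on Integral Curves}\label{sec:interpolation}

In this section $\ell$, $K$ and $A$ are fixed as in Theorem~\ref{theo:tower}. The letter $R$ stands for $A$, for a localisation of $A$, or for the completion $R_v$ of $A$ at a prime $v$. By a \emph{divisor} on $\cX_R$ we mean a relative effective Cartier divisor; it is finite and flat over $R$. We write
\[
H_R(\delta)=H^0(\cX_R,\cO(\delta P_0)),
\]
and we view its elements as functions on $\cX_R\setminus P_0$. The coordinate $x$ identifies the divisor $hP_i$ with $\Spec R[x]/(x^h)$.

\subsection{The Complexity of a Divisor}

We use Riemann--Roch only in the range where it gives the same answer on all fibres.

\begin{lem}\label{lem:RR}
Let $\cL$ be a line bundle of degree $\delta$ and $Z$ a divisor of degree $z$ on $\cX_R$. The restriction $H^0(\cX_R,\cL)\to H^0(Z,\cL|_Z)$ has
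\begin{enumerate}
\item an $R$-linear right inverse if $\delta-z\geq2g-1$;
\item an $R$-linear left inverse if $\delta<z$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel is $H^0(\cL(-Z))$ and the cokernel embeds in $H^1(\cL(-Z))$. In case (i) the group $H^1$ vanishes on every fibre, hence over $R$. The restriction is then a surjection onto a projective module.

In case (ii) the group $H^0$ vanishes on every fibre and $H^1$ has constant dimension. So $H^0(\cL(-Z))=0$ and $H^1(\cL(-Z))$ is locally free. The restriction is thus injective with a finitely generated torsion-free cokernel, which is projective over the Dedekind ring $R$.
\end{proof}

For the rest of this section, fix $n\geq1$ and let $\cX$ be the curve of Theorem~\ref{theo:tower} for $m=n$, so that $g\leq10n$.

\begin{prop}\label{prop:divisor}
Suppose that $R$ is principal. If $Z=\Spec B$ is a divisor of degree at most $24n$ on $\cX_R$ disjoint from $P_0$, then $\mu_R(B)\leq89^2n$.
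\end{prop}

\begin{proof}
By Lemma~\ref{lem:RR}~(i), the restriction $H_R(44n)\to B$ has a right inverse $b\mapsto f_b$. The product $bb'$ is the restriction to $Z$ of $f_bf_{b'}\in H_R(88n)$. By Lemma~\ref{lem:RR}~(ii), this function is recovered linearly from its restriction to $89(P_1+\dots+P_n)$. That restriction is obtained from those of $f_b$ and $f_{b'}$ by $n$ products in $R[x]/(x^{89})$, each of which takes at most $89^2$ multiplications.
\end{proof}

The case where $Z$ is a multiple of $P_1$ already covers the product of polynomials. Rings of integers require one more step.

\subsection{Comparison of Algebras}\label{sub:comparison}

Suppose that $R$ is principal, with fraction field $L$. Let $\Lambda$ and $B$ be commutative $R$-algebras which are free of finite rank, with $\Lambda$ of rank $n$. Let $p_0,\dots,p_{2n-2}\in\QQ[X]$ be the Lagrange polynomials for the points $0,\dots,2n-2$.

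\para Consider a quadruple
\begin{equation}\label{eq:quadruple}
(\theta,\theta',\eta,\beta)\in\Lambda_L\times B_L\times B_L\times\Hom_L(B_L,\Lambda_L)
\end{equation}
in which $\theta$ generates the $L$-algebra $\Lambda_L$, and $\beta$ is only required to be linear. For $u\in\Lambda_L$, let $a_u\in L[X]$ be the polynomial of degree less than $n$ with $a_u(\theta)=u$. Put
\[
\alpha(u)=\eta\,a_u(\theta'),\qquad w_j=p_j(\theta)-\beta\bigl(\eta^2p_j(\theta')\bigr).
\]
Interpolation of the polynomial $a_ua_{u'}$ gives the identity
\begin{equation}\label{eq:error}
uu'=\beta\bigl(\alpha(u)\alpha(u')\bigr)+\sum_{j=0}^{2n-2}a_u(j)\,a_{u'}(j)\,w_j .
\end{equation}

\begin{defi}[Comparison]\label{defi:comparison}
The quadruple is a \emph{comparison from $\Lambda$ to $B$} if $\alpha(\Lambda)\subset B$, if $\beta(B)\subset\Lambda$, and if $a_u(j)a_{u'}(j)w_j\in\Lambda$ for all $u,u'\in\Lambda$ and all $j$.
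\end{defi}

\begin{lem}\label{lem:comparison}
If there is a comparison from $\Lambda$ to $B$, then $\mu_R(\Lambda)\leq\mu_R(B)+2n-1$.
\end{lem}

\begin{proof}
The first term of Eq.~\eqref{eq:error} takes $\mu_R(B)$ multiplications. As $R$ is principal, the nonzero form $u\mapsto a_u(j)$ can be written $c_j\lambda_j$, with $c_j\in L$ and $\lambda_j\colon\Lambda\to R$ surjective. The last condition of Definition~\ref{defi:comparison} then says that $c_j^2w_j\in\Lambda$. So each remaining term has the shape required in Eq.~\eqref{eq:formula}.
\end{proof}

\begin{rem}\label{rem:open}
Over a completion $R_v$, being a comparison is an \emph{open} condition on the quadruple together with the structure constants of $B$. Indeed, $\theta$ is a generator when a determinant is nonzero. The other conditions ask that finitely many continuous functions of these data take values in $R_v$, which is open in its fraction field.
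\end{rem}

\para Locally, a product of monogenic algebras can be compared with a product of algebras of jets.

\begin{lem}\label{lem:local}
Let $R=R_v$ and let $\Lambda=\prod_{i=1}^rR[y_i]/(f_i)$, with $f_i$ monic of degree $d_i\geq1$. For every commutative $R$-algebra $B'$ which is free of finite rank, there is a comparison from $\Lambda$ to
\[
B=\prod_{i=1}^rR[x]/(x^{2d_i})\times B'.
\]
\end{lem}

\begin{proof}
Let $p$ be the residue characteristic. Let $M$ be a large common multiple of the $d_i$, and put $\varpi_i=p^{M/d_i}$. For $e\in\{1,2\}$ consider the map
\[
\Psi_e\colon L[X]_{<en}\longrightarrow\prod_{i=1}^rL[x]_{<ed_i}
\]
which sends $a$ to the family of the polynomials $a(i+\varpi_ix)$, with their terms of degree at least $ed_i$ discarded. It is bijective by Hermite interpolation at the points $1,\dots,r$.

We claim that, for $M$ large, \emph{if $\Psi_e(a)$ has coefficients in $R$, then the discarded terms have coefficients in $pR$}. Let $a_{ij}$ be the $j$-th Taylor coefficient of $a$ at $i$. For $j<ed_i$ the hypothesis gives
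\[
|a_{ij}|\leq|\varpi_i|^{-(ed_i-1)}\leq|p|^{-eM+M/n}.
\]
Every other $a_{ij}$ is a linear combination of these, with coefficients independent of $M$. It is therefore bounded by $c\,|p|^{-eM+M/n}$, with $c$ independent of $M$ and $a$. For $j\geq ed_i$ we have $|\varpi_i^j|\leq|p|^{eM}$, so that $|a_{ij}\varpi_i^j|\leq c\,|p|^{M/n}$. This proves the claim.

Now put
\[
\theta=(i+\varpi_iy_i)_i,\qquad\theta'=\bigl((i+\varpi_ix)_i,0\bigr),\qquad\eta=\bigl((1)_i,0\bigr).
\]
Let $W$ be the lattice of those $a\in L[X]_{<n}$ for which $\Psi_1(a)$ is integral. By the claim, $a\mapsto a(\theta)$ maps $W$ into $\Lambda$. It is congruent modulo $p$ to the isomorphism obtained by substituting $y_i$ for $x$ in $\Psi_1(a)$, so it is an isomorphism. Hence $\theta$ generates $\Lambda_L$, and $a_u\in W$ for $u\in\Lambda$. The claim then also gives $\alpha(\Lambda)\subset B$.

Identify $L[x]/(x^{2d_i})$ with $L[x]_{<2d_i}$, and for $(b,b')\in B_L$ set
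\[
\beta(b,b')=\bigl(\Psi_2^{-1}(b)\bigr)(\theta).
\]
The claim for $e=2$ gives $\beta(B)\subset\Lambda$. Finally $\beta(\eta^2a(\theta'))=a(\theta)$ for every $a$ of degree less than $2n$, so all the $w_j$ vanish.
\end{proof}

\para The degrees $d_i$ depend on the prime. They are reconciled by choosing one divisor on $\cX$ with a prescribed shape near each of finitely many primes.

\begin{defi}
A commutative ring $\Lambda$, free of finite rank over $\ZZ$, is \emph{locally monogenic} if for every prime $p$ the ring $\Lambda\otimes\ZZ_p$ is a product of algebras $\ZZ_p[y]/(f)$ with $f$ monic.
\end{defi}

The rings $\ZZ[X]/(f)$ with $f$ monic are locally monogenic. So are rings of integers, because the valuation ring of a finite extension of $\QQ_p$ is generated over $\ZZ_p$ by one element (\cite{Ser79}, III \S6, Prop.~12).

\begin{prop}\label{prop:semilocal}
Let $\Lambda$ be locally monogenic of rank $n$. Let $\Sigma$ be a nonempty finite set of rational primes not containing $\ell$, and let $R$ be the semilocal ring of $\cO_K$ at the primes above $\Sigma$. Then
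\[
\mu_R(\Lambda\otimes R)\leq(89^2+2)\,n .
\]
\end{prop}

\begin{proof}
The ring $R$ is principal. Let $v$ be one of its maximal ideals. Then $\Lambda\otimes R_v$ is a product of monogenic algebras, of ranks $d_1,\dots,d_r$ with sum $n$.

Apply Lemma~\ref{lem:RR}~(i) to the divisor $P_0+\sum_i(2d_i+1)P_i$, whose degree is at most $4n$. It gives a section $s_v\in H_{R_v}(24n)$ which generates $\cO(24nP_0)$ along $P_0$ and satisfies
\[
s_v\equiv x^{2d_i}\bmod x^{2d_i+1}\quad\text{at }P_i,\qquad 1\leq i\leq r.
\]
The fibres of $\cX$ are integral and $s_v$ vanishes identically on none of them, so its zero scheme is a divisor. This divisor is the disjoint union of $\sum_i2d_iP_i$ and a residual divisor. Its ring $B_v$ is thus of the form considered in Lemma~\ref{lem:local}, and there is a comparison from $\Lambda\otimes R_v$ to $B_v$.

Let $\nu\geq1$. By the Chinese remainder theorem there is an $s\in H_R(24n)$ with $s\equiv s_v \bmod v^\nu$ for all $v$. It generates $\cO(24nP_0)$ along $P_0$. Its zero scheme $\Spec B$ is therefore a divisor of degree $24n$ disjoint from $P_0$, and we have isomorphisms of algebras
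\[
B/v^\nu B\simeq B_v/v^\nu B_v .
\]
Lifting bases, we see that $B\otimes R_v$ and $B_v$ have structure constants which are congruent modulo $v^\nu$. By Remark~\ref{rem:open}, if $\nu$ is large, there is for each $v$ a comparison from $\Lambda\otimes R_v$ to $B\otimes R_v$.

Fix such a $\nu$, and hence $B$. For each $v$, the comparisons form a nonempty open subset of the $v$-adic completion of the $K$-vector space in Eq.~\eqref{eq:quadruple}. By weak approximation, some quadruple over $K$ lies in all these open sets. It satisfies the integrality conditions at every maximal ideal of $R$, so it is a comparison from $\Lambda\otimes R$ to $B$. We conclude by Lemma~\ref{lem:comparison} and Proposition~\ref{prop:divisor}.
\end{proof}

\section{Multiplication over the Integers}\label{sec:integers}

We now descend to $\QQ$ and combine the towers for $\ell=3$ and $\ell=5$, first for secret sharing and then for bilinear complexity. Put $e_\ell=[K_\ell:\QQ]$, and fix a $\ZZ$-basis of $\cO_{K_\ell}$ whose first element is $1$. Let $\kappa_\ell\colon K_\ell\to\QQ$ be the first coordinate in this basis. It is a linear retraction which maps $\cO_{K_\ell}$ to $\ZZ$.

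\subsection{Black-Box Secret Sharing}

In what follows $\ZZ^n$ is a ring under the coordinatewise product.

\begin{defi}[Black-box scheme]\label{defi:scheme}
A \emph{black-box scheme} for $n$ players and $n$ secrets, with shares of size $e$, consists of a commutative ring $T$ which is free of rank $e$ over $\ZZ$, a free $\ZZ$-module $V$ of finite rank, and linear maps
\[
\varphi_0\colon V\to\ZZ^n,\qquad\varphi_1,\dots,\varphi_n\colon V\to T.
\]
\begin{enumerate}
\item A set $I\subset\{1,\dots,n\}$ \emph{learns nothing} if there is a linear map $\rho\colon\ZZ^n\to V$ with $\varphi_0\rho=\mathrm{id}$ and $\varphi_i\rho=0$ for $i\in I$.
\item A set $J\subset\{1,\dots,n\}$ \emph{recovers $k$-fold products} if there is a linear map $\lambda\colon T^J\to\ZZ^n$ such that, for all $z_1,\dots,z_k\in V$,
\[
\lambda\Bigl(\bigl(\varphi_j(z_1)\cdots\varphi_j(z_k)\bigr)_{j\in J}\Bigr)=\varphi_0(z_1)\cdots\varphi_0(z_k).
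\]
\end{enumerate}
\end{defi}

Let $E$ be a finite abelian group. To share $a\in E^n$, the dealer draws $z\in V\otimes E$ uniformly subject to $\varphi_0(z)=a$, and gives $\varphi_i(z)\in T\otimes E\simeq E^e$ to the $i$-th player. Under (i), translation by $\rho(a'-a)$ shows that the shares held by $I$ have the same distribution for any two secrets $a$ and $a'$. The identity in (ii) is multilinear, so it persists after tensoring with any ring $E$. For $k=1$ it is ordinary reconstruction, and needs no ring structure.

\begin{theo}\label{theo:sharing}
Let $0<\varepsilon\leq1$, $n\geq1$ and $0\leq t\leq n$. There is a black-box scheme for $n$ players and $n$ secrets, with shares of size at most $42(e_3+e_5)/\varepsilon$, in which every set of at most $t$ players learns nothing and, for every $k\geq1$, every set of at least $k(t+\varepsilon n)$ players recovers $k$-fold products.
\end{theo}

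\begin{proof}
Put $h=\lfloor41/\varepsilon\rfloor+1$ and $\delta=ht+41n$, and set
\[
T=T_3\times T_5,\qquad T_\ell=\cO_{K_\ell}[x]/(x^h).
\]
The rank of $T$ is $h(e_3+e_5)\leq42(e_3+e_5)/\varepsilon$.

For each $\ell$, take the curve of Theorem~\ref{theo:tower} with $m=2n$, so that $g\leq20n$. For a function $f$ on it which is regular outside $P_0$, write
\[
\mathrm{jet}_i(f)=f|_{hP_i}\in T_\ell[1/\ell]\quad(1\leq i\leq n),\qquad
\mathrm{ev}(f)=\bigl(f(P_{n+1}),\dots,f(P_{2n})\bigr).
\]

Let $b$ run over the standard basis of $\ZZ^n$, and $I$ over the sets of at most $t$ players. Since $\delta-(ht+n)\geq2g$, Lemma~\ref{lem:RR}~(i) gives functions $f_{\ell,I,b}\in H_A(\delta)$ with
\[
\mathrm{ev}(f_{\ell,I,b})=b,\qquad\mathrm{jet}_i(f_{\ell,I,b})=0\quad\text{for }i\in I.
\]
There are finitely many of them, so we may choose $M$ such that $\ell^M\mathrm{jet}_i(f_{\ell,I,b})\in T_\ell$ for all $\ell$, $I$, $b$ and all $1\leq i\leq n$. Let $V$ be the $\ZZ$-span of the triples
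\[
z_{I,b}=\bigl(b,\;3^Mf_{3,I,b},\;5^Mf_{5,I,b}\bigr).
\]
It is finitely generated and torsion-free, hence free. Every $z=(a,f_3,f_5)\in V$ satisfies $\mathrm{ev}(f_\ell)=\ell^Ma$. We define
\[
\varphi_0(z)=a,\qquad\varphi_i(z)=\bigl(\mathrm{jet}_i(f_3),\mathrm{jet}_i(f_5)\bigr)\in T.
\]
The map $\rho\colon b\mapsto z_{I,b}$ shows that $I$ learns nothing.

Suppose now that $|J|\geq k(t+\varepsilon n)$, so that $h|J|>k\delta$. By Lemma~\ref{lem:RR}~(ii) there is, for each $\ell$, an $A$-linear map $T_\ell[1/\ell]^J\to A^n$ which sends $(\mathrm{jet}_j(f))_{j\in J}$ to $\mathrm{ev}(f)$ for all $f\in H_A(k\delta)$. Compose it with $\kappa_\ell$ in each coordinate, and multiply by a power $\ell^{M'}$ large enough to obtain a map $\lambda_\ell\colon T_\ell^J\to\ZZ^n$.

The maps $\mathrm{jet}_j$ and $\mathrm{ev}$ are multiplicative. Hence $\lambda_\ell$ sends the $T_\ell$-component of $(\varphi_j(z_1)\cdots\varphi_j(z_k))_{j\in J}$ to
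\[
\ell^{M'+kM}\,\varphi_0(z_1)\cdots\varphi_0(z_k).
\]
A power of $3$ and a power of $5$ are coprime, so an integral combination of $\lambda_3$ and $\lambda_5$ is the required map $\lambda$.
\end{proof}

\begin{rem}\mbox{}
\begin{enumerate}
\item If $t\leq(1/3-\varepsilon)n$, then $n-t\geq2(t+\varepsilon n)$. Products are then recovered after the removal of any $t$ players, which is the property of \emph{strong multiplication}.
\item The share size is optimal up to a constant factor. Suppose that $I\subset J$, that $I$ learns nothing and that $J$ recovers the secrets. Then $a\mapsto(\varphi_j\rho(a))_{j\in J\setminus I}$ is injective on $\ZZ^n$, so $e\geq n/|J\setminus I|$.
\end{enumerate}
\end{rem}

\subsection{Integral Bilinear Formulas}

\para It remains to pass from the semilocal rings of Proposition~\ref{prop:semilocal} to $\ZZ$.

\begin{theo}\label{theo:rank}
Let $C=(89^2+2)(2e_3^2+e_5^2)$. Every locally monogenic ring $\Lambda$ of rank $n$ satisfies
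\[
\mu_\ZZ(\Lambda)\leq Cn .
\]
\end{theo}

\begin{proof}
Let $\ell$, $\Sigma$ and $R$ be as in Proposition~\ref{prop:semilocal}. Then $R=\cO_{K_\ell}\otimes\ZZ_{(\Sigma)}$, where $\ZZ_{(\Sigma)}$ is the ring of rational numbers whose denominators are prime to $\Sigma$. Restrict the formula given by that proposition to $a,b\in\Lambda$. Expand each of its linear forms in the chosen basis of $\cO_{K_\ell}$, and apply $\mathrm{id}\otimes\kappa_\ell$ to both sides. This gives a formula over $\ZZ_{(\Sigma)}$ with at most $e_\ell^2(89^2+2)n$ terms. Clearing denominators, we obtain an integral formula of the same length for $(a,b)\mapsto N\,ab$, where $N=N(\ell,\Sigma)$ is a positive integer divisible by no prime of $\Sigma$.

Put $N_0=N(3,\{2\})$ and let $\Sigma_0$ be the set of primes dividing $2N_0$. For $\ell\in\{3,5\}$ put $N_\ell=N(\ell,\Sigma_0\setminus\{\ell\})$. A prime dividing both $N_0$ and $N_\ell$ must equal $\ell$, so no prime divides all of $N_0$, $N_3$ and $N_5$. An integral combination of the three corresponding formulas therefore computes $ab$, with at most $Cn$ terms.
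\end{proof}

\begin{cor}\label{cor:poly}
For every $n\geq1$ there are linear forms $u_i,v_i$ on $\ZZ[X]_{<n}$ and polynomials $w_i\in\ZZ[X]$, with $1\leq i\leq2Cn$, such that
\[
fg=\sum_iu_i(f)\,v_i(g)\,w_i
\]
for all polynomials $f,g$ of degree less than $n$ with coefficients in any ring, commutative or not.
\end{cor}

\begin{proof}
Apply Theorem~\ref{theo:rank} to $\ZZ[X]/(X^{2n-1})$. The resulting identity is bilinear over $\ZZ$, so it extends to any ring of coefficients.
\end{proof}

Some hypothesis on $\Lambda$ is needed in Theorem~\ref{theo:rank}. Every symmetric bilinear map $\ZZ^m\times\ZZ^m\to\ZZ^m$ is part of the product of a graded ring $\ZZ\oplus\ZZ^m\oplus\ZZ^m$, and by a count of parameters a general one requires at least a constant times $m^2$ multiplications.

\para\label{para:outlook} The constants obtained here are governed by the degrees of $K_3$ and $K_5$. These fields are cut out by open subgroups lying deep in the Galois image, and our construction gives them no useful bound. It would be of interest to find towers with disjoint sets of bad primes over small fields, and to estimate $\limsup_n\mu_\ZZ(\ZZ[X]/(X^n))/n$.

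The arguments also give no control on the integers which occur in the formulas and in the schemes. Bounds for these integers, together with an efficient computation of the spaces $H_A(\delta)$, would be the next step towards using Theorem~\ref{theo:sharing} in secure computation over arbitrary rings.

\end{document}
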